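\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SOut}{\operatorname{SOut}}
\newcommand{\Z}{\mathbf{Z}}

\begin{document}

\title[The three-torus and $\Out(F_3)$]{The mapping class group of the genus three Heegaard splitting of the three-torus is $\Out(F_3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of the genus three Heegaard splitting of the 3-torus is isomorphic to $\Out(F_3)$ and commutes with a hyperelliptic involution of the Heegaard surface. This strengthens Johnson's finite generating set to a complete description of the group. It follows that $\Out(F_3)$ is linear and that an index two subgroup of $\Out(F_3)$ lifts to the genus three handlebody group.
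\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,H_1,H_2)$ be a genus $g$ Heegaard splitting of a closed, oriented 3-manifold $M$. We write $\Mod(M,\Sigma)$ for the group of orientation preserving automorphisms of the pair $(M,\Sigma)$, up to isotopies that preserve $\Sigma$. The classes that preserve each handlebody form a subgroup of index at most two, the \textit{Goeritz group}. Its action on the free group $\pi_1(H_1)=F_g$ defines a homomorphism $\rho$ to $\Out(F_g)$.

Up to isotopy, $T^3$ has only one Heegaard splitting of genus three~\cite{BO}. Johnson~\cite{J} found eight elements that generate its mapping class group. As far as we know, it has not been decided since whether this group is finitely presented. Here we identify the group. Let $\SOut(F_3)$ be the index two subgroup of $\Out(F_3)$ that acts on the abelianization with determinant one.

\begin{Thm}
\label{mainthm}
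For a genus three Heegaard splitting $(\Sigma,H_1,H_2)$ of $T^3$, the map $\rho$ is an isomorphism from the Goeritz group onto $\SOut(F_3)$, and it extends to an isomorphism
$$\Mod(T^3,\Sigma)\cong\Out(F_3).$$
Moreover, there is a hyperelliptic involution of $\Sigma$ that commutes, up to isotopy, with every element of $\Mod(T^3,\Sigma)$.
\end{Thm}

In particular, the group is finitely presented. An explicit presentation of the Goeritz group appears in Section~\ref{twistsect}. The subgroup of isotopy trivial automorphisms behaves differently.

\begin{Cor}
\label{kernelcor}
The kernel of the natural map $\Mod(T^3,\Sigma)\to SL_3(\Z)$ is finitely generated but not finitely presented.
\end{Cor}

Read in the other direction, the theorem gives new information about $\Out(F_3)$. Formanek and Procesi~\cite{FP} proved that $\operatorname{Aut}(F_n)$ is not linear for $n\geq3$, so $\Out(F_n)$ is not linear for $n\geq4$. Bridson and Vogtmann~\cite{BV} asked about the one remaining case.

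\begin{Cor}
\label{linearcor}
The group $\SOut(F_3)$ embeds in the mapping class group of a sphere with eight marked points. Consequently $\Out(F_3)$ has a faithful, finite dimensional complex representation.
\end{Cor}

This is a rank three counterpart of the relation between $\operatorname{Aut}(F_2)$ and the four strand braid group found by Dyer, Formanek and Grossman~\cite{DFG}. Next, Hensel~\cite{H} showed that for $g\geq4$ no finite index subgroup of $\Out(F_g)$ lifts to the genus $g$ handlebody group, and he left open the case $g=3$.

\begin{Cor}
\label{splitcor}
The homomorphism from the genus three handlebody group to $\Out(F_3)$ splits over $\SOut(F_3)$.
\end{Cor}

Finite presentations of Goeritz groups are known for the genus two splitting of $S^3$, by Akbas~\cite{A} and Cho~\cite{C}, and for the other reducible genus two splittings, by Cho and Koda~\cite{CK}. Iguchi and Koda~\cite{IK} computed the groups of certain splittings that come from twisted book decompositions. In genus three, finite generation was proved for $S^3$ by Freedman and Scharlemann~\cite{FS} and for connected sums of two lens spaces by Chen and Zou~\cite{CZ}. A recent preprint of Iguchi~\cite{I} treats $S^3$ in every genus. We prove nothing here about the stabilized splittings of $T^3$, those of genus four or more.

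The proof has two halves. In Sections~\ref{pairsect} and~\ref{twistsect} we lift the Nielsen generators of $\SOut(F_3)$ to the Goeritz group and show that the lifts satisfy Gersten's relations. This already gives Corollaries~\ref{linearcor} and~\ref{splitcor}. In Sections~\ref{standardsect} to~\ref{isotopysect} we show that the lifts generate. The second half follows Johnson's idea of tracking a pair of disjoint disks while a sweep-out moves relative to a torus fibration, which builds on~\cite{RS,CS,BS}. We do not rely on the results of~\cite{J}, and we recover its main theorem at the end.

\section{The Heegaard splitting}
\label{modelsect}

We work in the smooth category. A \textit{loop} in $\Sigma$ is a simple closed curve, usually taken up to isotopy, and $t_c$ is the Dehn twist about the loop $c$. A \textit{meridian} of $H_n$ is an essential loop in $\Sigma$ that bounds a disk in $H_n$. By Dehn's lemma, it is enough for the loop to be null-homotopic in $H_n$. An automorphism of a handlebody is determined up to isotopy by its restriction to the boundary. Thus the Goeritz group, which we denote by $G$, is the subgroup of $\Mod(\Sigma)$ that extends over both handlebodies. For the facts about surfaces used below, see~\cite{E,FM}.

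Write $T^3=(\mathbf{R}/2\pi\Z)^3$ and define
$$f(x)=\cos x_1+\cos x_2+\cos x_3.$$
Let $H_1=\{f\geq0\}$, $H_2=\{f\leq0\}$ and $\Sigma=f^{-1}(0)$. The function $f$ is Morse. Its critical points in $H_1$ are one maximum and three points of index two, so $H_1$ is a genus three handlebody. The three coordinate circles through the origin form a spine $K_1$ for $H_1$, and they give a basis $a_1,a_2,a_3$ for $F_3=\pi_1(H_1)$. Likewise $H_2$ is a handlebody with spine $K_2=K_1+(\pi,\pi,\pi)$.

Inclusion identifies the abelianization of $F_3$ with $\pi_1(T^3)$. An automorphism of $T^3$ that preserves $H_1$ therefore preserves orientation exactly when its image under $\rho$ has determinant one. In particular $\rho(G)\subset\SOut(F_3)$.

A \textit{rotation} will mean a signed permutation of the coordinates with determinant one. Each rotation preserves $f$ and so defines an element of $G$. We also need the involution
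$$\iota(x)=(\pi,\pi,\pi)-x.$$
It reverses the orientation of $T^3$ and satisfies $f\circ\iota=-f$. Hence it swaps the handlebodies and preserves the orientation of $\Sigma$. Its eight fixed points $(\pm\frac\pi2,\pm\frac\pi2,\pm\frac\pi2)$ all lie in $\Sigma$, so $\Sigma/\iota$ is a sphere and $\iota|_\Sigma$ is hyperelliptic. This symmetry is familiar from genus three minimal surfaces in flat tori~\cite{Me}.

\section{Defining pairs}
\label{pairsect}

Adapting the terminology of~\cite{J}, we make the following definition.

\begin{Def}
A \textit{defining pair} consists of a meridian of $H_1$ and a meridian of $H_2$ that are disjoint.
\end{Def}

For $k\in\{1,2,3\}$, let
$$d_k=\Sigma\cap\{x_k=\pi\},\qquad e_k=\Sigma\cap\{x_k=0\}=\iota(d_k).$$
The loop $d_k$ bounds the disk $D_k=H_1\cap\{x_k=\pi\}$, so $w_k=(d_k,e_k)$ is a defining pair. The three pairs are permuted by rotations. We give arguments for $k=3$ and abbreviate $d_3,e_3,D_3$ to $d,e,D$.

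In the $(x_1,x_2)$-torus, let
$$P=\{\cos x_1+\cos x_2\geq-1\},\qquad B=\{\cos x_1+\cos x_2\geq1\}.$$
Then $P$ is a once punctured torus and $B$ is a disk in its interior. Cutting $H_1$ along $D$ gives a genus two handlebody $V$. Forgetting $x_3$ maps $V$ onto $P$, with fibers that are intervals over the interior of $P$ and points over $\partial P$. The loop $e$ cuts $\partial V$ into a top $P^+$ and a bottom $P^-$, and we identify each with $P$ by this projection. The inclusions $P^\pm\to V$ are homotopy equivalences, and $\pi_1(V)=\langle a_1,a_2\rangle\subset F_3$.

The two copies of $D$ in $\partial V$ are the disks $B^\pm\subset P^\pm$ lying over $B$. Removing their interiors from $P^\pm$ leaves the two twice punctured tori $S^\pm$ into which $d\cup e$ cuts $\Sigma$. The loop $d_1$ is the union of the two copies of the non-separating arc
$$\gamma=P\cap\{x_1=\pi\}.$$

The next lemma is a case of a uniqueness statement in~\cite{J}. We include a direct proof.

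\begin{Lem}
\label{uniquelem}
The only meridian of $H_1$ disjoint from $e_k$ is $d_k$. The only meridian of $H_2$ disjoint from $d_k$ is $e_k$.
\end{Lem}

\begin{proof}
The involution $\iota$ exchanges the two statements, so we prove the first. Let $c\subset\Sigma\setminus e$ be a meridian of $H_1$, isotoped in $\Sigma\setminus e$ to meet $d$ in as few points as possible. Choose a disk bounded by $c$ that meets $D$ transversely and only in arcs.

If there are any such arcs, an outermost one cuts off a disk in $V$. Its boundary is made of an arc of $c$ in $S^\pm$ and an arc in $B^\pm$. This boundary is null-homotopic in $V$, so it bounds a disk in $P^\pm$. Thus $c$ and $d$ form a bigon in $S^\pm$, contradicting minimality.

Hence $c$ lies in one of $S^\pm$ and is null-homotopic in $V$. It bounds a disk in $P^\pm$, and this disk contains $B^\pm$ because $c$ is essential in $\Sigma$. So $c$ is parallel to $d$.
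\end{proof}

\begin{Lem}
\label{injectlem}
Let $\psi$ be an orientation preserving automorphism of $H_1$ that preserves $d_k$ and $e_k$ and is trivial in $\Out(F_3)$. Then $\psi|_\Sigma$ is isotopic to a power of $t_{d_k}$. If $\psi|_\Sigma$ also extends over $H_2$, then it is isotopic to the identity.
\end{Lem}

\begin{proof}
We first show that $t_e^n$ does not extend over $H_1$ when $n\neq0$. Let $u\in\pi_1(P)$ be the boundary loop, and let $v$ be the loop obtained by closing up $\gamma$ along $\partial P$. The meridian $d_1$ crosses $e$ twice with opposite signs, so $t_e^n(d_1)$ represents $vu^{n}v^{-1}u^{-n}$ in $\pi_1(V)=\pi_1(P)$, for a suitable orientation of $u$. Commuting elements of a free group are powers of a common element. Since $u^n$ is non-trivial and null-homologous while $v$ is not null-homologous, they do not commute. Thus $t_e^n(d_1)$ is not a meridian of $H_1$. Applying $\iota$, we see also that no non-zero power of $t_d$ extends over $H_2$.

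Now isotope $\psi$ so that it preserves $e$ and $D$ and fixes the point $p=(0,0,\pi)\in D$. It acts trivially on homology and $D$ is dual to $a_3$, so it preserves each side of $D$. It therefore induces an automorphism of $V$ that preserves each of $P^\pm$ and fixes the two copies $p^\pm$ of $p$.

Let $A^\pm\subset\pi_1(H_1,p)$ be the image of $\pi_1(V,p^\pm)$. Let $\ell$ be the class of the third coordinate circle, which runs in $V$ from $p^-$ to $p^+$. Then
$$\pi_1(H_1,p)=A^-*\langle\ell\rangle,\qquad A^+=\ell^{-1}A^-\ell.$$
By assumption $\psi_*$ is conjugation by some element, and this element normalizes both $A^-$ and $A^+$. A non-trivial free factor is its own normalizer and $A^-\cap A^+$ is trivial, so $\psi_*$ is the identity.

Thus $\psi$ acts trivially on $\pi_1(P^\pm,p^\pm)$. Its restriction to $P^\pm$ is then isotopic to the identity by an isotopy that fixes $p^\pm$ and may rotate the boundary. Hence $\psi$ is trivial in the mapping class group of $\Sigma\setminus(d\cup e)$, and $\psi|_\Sigma=t_d^mt_e^n$ for some $m$ and $n$~\cite[Proposition 3.20]{FM}. Both $\psi|_\Sigma$ and $t_d$ extend over $H_1$, so $n=0$ by the first paragraph. If $\psi|_\Sigma$ extends over $H_2$, then $m=0$ as well.
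\end{proof}

\section{Twists along tori}
\label{twistsect}

Let $a,b\in\{a_1^{\pm1},a_2^{\pm1},a_3^{\pm1}\}$ with $a\neq b^{\pm1}$. The \textit{Nielsen automorphism} $E_{ab}$ sends $a$ to $ab$ and fixes the two basis elements other than $a^{\pm1}$. If $b=a_k^{\pm1}$, we call $k$ the \textit{direction} of $E_{ab}$.

\begin{Lem}
\label{liftlem}
Each $E_{ab}$ has a lift $\lambda_{ab}\in G$ that commutes with $\iota$ and preserves $w_l$ whenever $l$ is not the direction of $E_{ab}$.
\end{Lem}

\begin{proof}
Let $\{i,j,k\}=\{1,2,3\}$. For signs $\varepsilon$ and $\delta$, define
$$c_{\varepsilon\delta}=\{x\in\Sigma \mid x_i=\varepsilon u,\ x_j=\delta u\text{ for some }u\in[0,\pi]\}.$$
The equation $2\cos u+\cos x_k=0$ determines $u\in[\frac\pi3,\frac{2\pi}3]$ as a smooth function of $x_k$. Thus the $c_{\varepsilon\delta}$ are four disjoint loops, each disjoint from $w_i$ and $w_j$. The involution $\iota$ replaces $(u,x_k)$ by $(\pi-u,\pi-x_k)$, so it takes each of these loops to itself.

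Choose a smooth, even function $\beta:\mathbf{R}/2\pi\Z\to(0,\pi)$ that is increasing on $[0,\pi]$ and satisfies $\beta(u)=u$ on $[\frac\pi4,\frac{3\pi}4]$. Consider the torus
$$T=\{x_i=\varepsilon\beta(x_j)\}.$$
On $T$ we have $f>0$ where $|x_j|\leq\frac\pi4$, and $f<0$ where $\frac{3\pi}4\leq|x_j|\leq\pi$. So $T$ meets $\Sigma$ transversely in $c_{\varepsilon+}\cup c_{\varepsilon-}$, and it meets each handlebody in an annulus.

Twist $T^3$ along $T$ in the direction of these two loops, using a collar of $T$ in which $\Sigma$ is a product. The twist preserves both handlebodies, and its restriction to $\Sigma$ is
$$\big(t_{c_{\varepsilon+}}t_{c_{\varepsilon-}}^{-1}\big)^{\pm1}.$$
This commutes with $\iota$ and preserves $w_i$ and $w_j$.

The torus $T$ misses the coordinate circles $a_j$ and $a_k$ and crosses $a_i$ once. The core of $T\cap H_1$ is parallel to $a_k$ through the annulus $\{0\leq\varepsilon x_i\leq\beta(0),\ x_j=0\}\subset H_1$. Therefore the twist and its inverse fix $a_j$ and $a_k$. They send $a_i$ to $a_k^{\pm1}a_i$ if $\varepsilon$ is positive, and to $a_ia_k^{\pm1}$ if $\varepsilon$ is negative. As $i$, $k$ and $\varepsilon$ vary, we obtain every $E_{ab}$.
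\end{proof}

Gersten~\cite{Ge} proved that the determinant one subgroup of $\operatorname{Aut}(F_3)$ is presented by the generators $E_{ab}$ and the relations (R1)--(R4) below. We compose from right to left.
\begin{itemize}
\item[(R1)] $E_{ab}E_{ab^{-1}}=1$.
\item[(R2)] $E_{ab}E_{a'b'}=E_{a'b'}E_{ab}$ if $a\neq a'$, $a\neq (b')^{\pm1}$ and $a'\neq b^{\pm1}$.
\item[(R3)] $E_{bb'}E_{ab}=E_{ab}E_{bb'}E_{ab'}$ if $a\neq(b')^{\pm1}$.
\item[(R4)] $W_{ab}=W_{a^{-1}b^{-1}}$ and $W_{ab}^4=1$, where $W_{ab}=E_{b^{-1}a^{-1}}E_{a^{-1}b}E_{ba}$.
\end{itemize}
To present $\SOut(F_3)$, we add the relations that kill conjugation by each $b$:
\begin{itemize}
\item[(R5)] $\prod_{a\neq b^{\pm1}}E_{ab}=1$.
\end{itemize}
The only feature of this presentation that we use is that \textit{no relation involves all three directions}.

Let $L\subset G$ be the subgroup generated by the $\lambda_{ab}$.

\begin{Lem}
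\label{sectionlem}
The restriction $\rho:L\to\SOut(F_3)$ is an isomorphism, and every element of $L$ commutes with $\iota$.
\end{Lem}

\begin{proof}
Take a relator from (R1)--(R5), and let $l$ be a direction that does not occur in it. Replacing each $E_{ab}$ by $\lambda_{ab}$ gives an element of $G$ that preserves $w_l$ and lies in the kernel of $\rho$. By Lemma~\ref{injectlem}, this element is trivial. Thus $E_{ab}\mapsto\lambda_{ab}$ defines a homomorphism from $\SOut(F_3)$ onto $L$, and $\rho$ is its inverse. The last statement follows from Lemma~\ref{liftlem}.
\end{proof}

We will show that $L=G$, so (R1)--(R5) is a presentation of the Goeritz group in the generators $\lambda_{ab}$. These generators have a simple description in the sphere $\Sigma/\iota$. The twelve loops in the proof of Lemma~\ref{liftlem} project to the edges of a cube whose vertices are the branch points. Each $\lambda_{ab}$ projects to a half twist about one edge of a face, composed with the inverse half twist about the opposite edge of that face.

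\section{Standard pairs}
\label{standardsect}

\begin{Def}
A defining pair is \textit{standard} if it is the image of $w_3$ under an element of $L$. A meridian of $H_1$ is \textit{standard} if it belongs to a standard pair.
\end{Def}

The conclusion of Lemma~\ref{uniquelem} holds for every standard pair.

\begin{Lem}
\label{stablem}
The group $L$ contains every rotation, so $w_1$ and $w_2$ are standard. If $\psi$ is an orientation preserving automorphism of $H_1$ that preserves $d_k$ and $e_k$, then $\psi|_\Sigma=\lambda t_{d_k}^m$ for some integer $m$ and some $\lambda\in L$ that preserves $w_k$. If $\psi\in G$, then $\psi\in L$.
\end{Lem}

\begin{proof}
Suppose first that $\psi$ preserves each side of $D$, and use the notation from the proof of Lemma~\ref{injectlem}. Then $\psi_*$ preserves $A^-$ and sends $\ell$ to $u\ell$ for some $u\in A^-$. It acts on $A^-$ with determinant one, since $\psi$ preserves the orientation of $P^-$.

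The outer class of $\psi$ is thus represented by an automorphism that acts on $\langle a_1,a_2\rangle$ with determinant one and multiplies $a_3$ on the left by an element of $\langle a_1,a_2\rangle$. The determinant one subgroup of $\operatorname{Aut}(F_2)$ is generated by Nielsen automorphisms. So our automorphism is a product of $E_{ab}$ whose directions are $1$ and $2$. The corresponding product $\lambda$ of the $\lambda_{ab}$ preserves $w_3$. Lemma~\ref{injectlem}, applied to $\lambda^{-1}\psi$, gives $\psi|_\Sigma=\lambda t_d^m$, with $m=0$ if $\psi\in G$.

The same argument works for each $k$. In particular, the quarter turn about each coordinate axis is in $L$, and these generate the rotations. Finally, if $\psi$ swaps the sides of $D$, compose it with the half turn about the first axis. This half turn is in $L$, preserves $w_3$ and swaps the sides of $D$.
\end{proof}

We will apply the lemma in the following form. Let $\psi^+$ and $\psi^-$ be orientation preserving automorphisms of $P$ that are the identity on $B$. Assume they are isotopic relative to $\partial P$, by an isotopy that may move $B$. Then the map given by $\psi^\pm$ on $P^\pm$ extends over $V$ and descends to $H_1$. Since $t_d$ fixes every loop disjoint from $d$, we conclude:
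\begin{itemize}
\item[$(*)$] Some element of $L$ preserves $w_3$ and has the same effect as $(\psi^+,\psi^-)$ on all loops disjoint from $d$.
\end{itemize}

\begin{Lem}
\label{twopointlem}
Let $c$ be a non-separating meridian of $H_1$ that is disjoint from $d_k$ and meets $e_k$ transversely in two points. Then $c$ is standard.
\end{Lem}

\begin{proof}
After a rotation, $k=3$. The loop $c$ consists of two arcs $\gamma^\pm\subset P^\pm$. It is null-homotopic in $V$, so as arcs in $P$ these are homotopic, and hence isotopic, relative to their endpoints.

If they are boundary parallel in $P$, then $c$ bounds a disk in $\partial V$. Because $c$ does not separate $\Sigma$, this disk contains exactly one of $B^\pm$. So $c$ is parallel to $d$.

Otherwise the arcs are non-separating in $P$. Choose an orientation preserving automorphism $\psi^+$ of $P$ that takes $\gamma^+$ to $\gamma$. Choose $\psi^-$, isotopic to $\psi^+$ relative to $\partial P$, that takes $\gamma^-$ to $\gamma$. The disks $B$ and $\psi^\pm(B)$ lie in the connected surface $\operatorname{int}(P)\setminus\gamma$. After isotopies supported in this surface, both $\psi^\pm$ are the identity on $B$. By $(*)$, an element of $L$ takes $c$ to $d_1$.
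\end{proof}

\begin{Lem}
\label{exchangelem}
Let $C$ be a collection of disjoint, pairwise non-parallel loops in $\Sigma$ whose union separates $\Sigma$. Assume each loop is non-zero in the homology of $T^3$, and that $C$ is disjoint from some standard pair. Then $C$ cuts $\Sigma$ into two four punctured spheres, and every defining pair disjoint from $C$ is standard.
\end{Lem}

\begin{proof}
Applying an element of $L$, we may assume $C$ is disjoint from $(d,e)$. A separating loop in $S^\pm$ is null-homologous in $T^3$, because $d$ and $e$ are. So each loop of $C$ is non-separating in the surface $S^\pm$ that contains it. A twice punctured torus contains at most two disjoint, non-parallel, non-separating loops. When there are two, they cut it into two pairs of pants, one adjacent to each boundary loop.

If $S^+$ contained at most one loop of $C$, then $S^+\setminus C$ would be connected. Every component of $S^-\setminus C$ would be joined to it across $d$ or $e$, and $C$ would not separate $\Sigma$. The same holds with $S^+$ and $S^-$ exchanged. Thus each of $S^\pm$ contains two loops of $C$, and $C$ cuts $\Sigma$ into four punctured spheres $Q_d\supset d$ and $Q_e\supset e$.

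Let $(d',e')$ be a defining pair disjoint from $C$. If $d'\subset Q_d$ or $e'\subset Q_e$, then Lemma~\ref{uniquelem} gives $(d',e')=(d,e)$. So assume $d'\subset Q_e$ and $e'\subset Q_d$. It is enough to find a standard meridian $d''$ of $H_1$ in $Q_e$. Indeed, $e'$ is then disjoint from $d''$, so Lemma~\ref{uniquelem} shows first that $(d'',e')$ is a standard pair and then that $d'=d''$.

The two loops of $C$ in $S^\pm$ cobound an annulus $R^\pm\subset P^\pm$ that contains $B^\pm$, and $Q_e$ is the complement of $R^+\cup R^-$ in $\partial V$. Let $r^\pm$ be the classes of the cores of $R^\pm$ in the first homology $\Z^2$ of $V$. Both are primitive.

The loop $d'$ bounds a disk in $V$ and is not parallel to a loop of $C$. It therefore divides the four boundary loops of $Q_e$ into two pairs. If it pairs a boundary loop of $R^+$ with one of $R^-$, then $r^+=\pm r^-$. Otherwise the disk cuts $V$ into two solid tori, one containing each annulus, and $r^+,r^-$ is a basis of $\Z^2$.

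Consider the model annuli
$$R_1=\{\cos x_1+2\cos x_2\geq0\},\qquad R_2=\{2\cos x_1+\cos x_2\geq0\}.$$
They lie in the interior of $P$, contain $B$ in their interiors, and have cores $a_1$ and $a_2$, respectively. Non-separating loops in $P$ are determined by their homology classes up to sign, and automorphisms of $P$ realize all of $SL_2(\Z)$. We can therefore choose orientation preserving maps $\psi^\pm$, isotopic relative to $\partial P$, such that $\psi^+(R^+)=R_1$ and $\psi^-(R^-)$ is $R_1$ or $R_2$. After isotopies supported in these annuli, both maps are the identity on $B$. By $(*)$, we may assume that $R^+=R_1$ and that $R^-$ is $R_1$ or $R_2$.

If $R^-=R_1$, then $d_2$ misses both annuli and we take $d''=d_2$.

If $R^-=R_2$, then $d_1$ misses $R^-$ and crosses $R^+$ in a single spanning arc. A regular neighborhood of $d_1\cup R^+$ in $\partial V$ is a once punctured torus that contains $B^+$ and misses $R^-$. Let $d''\subset Q_e$ be its boundary. This loop is a band sum of two copies of $d_1$, so it bounds a disk in $V$. It is homologous to $d$ in $\Sigma$, so it is non-separating. It is also disjoint from $d_1$. The loop $e_1$ misses $d_1$ and crosses each component of $\partial R^+$ once, at the points where $x_1=0$. Hence $e_1$ meets $d''$ in two points, and $d''$ is standard by Lemma~\ref{twopointlem} with $k=1$.
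\end{proof}

\section{Level loops}
\label{levelsect}

It remains to control the isotopy trivial elements of $G$.

\begin{Lem}
\label{keylem}
If $\phi\in G$ is isotopic to the identity as an automorphism of $T^3$, then the defining pair $\phi^{-1}(w_3)$ is standard.
\end{Lem}

We prove this in Section~\ref{isotopysect}, by following the intersections of a moving Heegaard surface with the \textit{level tori} $T_z=\{x_3=z\}$. The present section deals with a single position of the surface.

Let $\eta:\Sigma\to T^3$ be an embedding isotopic to the inclusion. It extends to an automorphism of $T^3$ isotopic to the identity, which we also call $\eta$. Its \textit{height function} is $h=x_3\circ\eta:\Sigma\to\mathbf{R}/2\pi\Z$. Let $C(\eta)$ be the set of isotopy classes of essential components of the regular level sets of $h$. This is a finite collection of disjoint loops. A regular level set persists under small perturbations, so
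\begin{equation}
\label{semi}
C(\eta)\subset C(\eta')\quad\text{for all $\eta'$ sufficiently close to $\eta$.}
\end{equation}
Moreover, \textit{every regular level set contains an essential loop}. This is because $h$ is non-trivial on $\pi_1(\Sigma)$, so its regular level sets are non-zero in the homology of $\Sigma$.

We call $\eta$ \textit{tame} if $h$ has finitely many critical points, the gradient of $h$ has index at least $-1$ at each of them, and no level set contains more than three of them.

\begin{Lem}
\label{levellem}
Suppose $\eta$ is tame and $C(\eta)$ contains no meridian of either handlebody. Then each loop of $C(\eta)$ is non-zero in the homology of $T^3$, the union of these loops separates $\Sigma$, and no complementary component is a pair of pants.
\end{Lem}

\begin{proof}
Suppose that some loop of $\eta(\Sigma)\cap T_z$, for a regular value $z$, is essential in $\eta(\Sigma)$ and bounds a disk in $T_z$. Choose an innermost such loop $c$. The loops of intersection inside its disk are inessential in $\eta(\Sigma)$. The part of the disk between $c$ and the outermost of these loops lies in one of the handlebodies $\eta(H_n)$, so $c$ is null-homotopic in that handlebody. This gives a meridian in $C(\eta)$, contrary to assumption. Hence each essential level loop is essential in its level torus, and represents a primitive class in the homology of $T^3$.

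Choose finitely many regular values, with exactly one critical value between consecutive ones, and let $Y$ be the union of their level sets. Let $Y'\subset Y$ be the union of the essential loops. Every loop of $C(\eta)$ is parallel to a loop of $Y'$. So the pieces obtained by cutting $\Sigma$ along $C(\eta)$ correspond to the non-annular pieces obtained by cutting along $Y'$.

Let $X$ be one of the latter. Remove from $X$ the maximal disks bounded by inessential loops of $Y$. What remains is a component $X_0$ of $\Sigma$ cut along $Y$. It lies between two consecutive chosen levels, so it contains at most three critical points. By the Poincar\'e--Hopf theorem,
$$\chi(X)\geq\chi(X_0)\geq-3.$$
Since $\chi(\Sigma)=-4$, there are at least two such pieces, and $C(\eta)$ separates.

Finally, suppose $X$ is a pair of pants. Its three boundary loops lie in at most two levels. Two of them therefore lie in the same level torus, where they have the same homology class up to sign. The class of the third is then divisible by two in the homology of $T^3$, so it is not primitive. This is a contradiction.
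\end{proof}

\section{Sweep-outs and isotopies}
\label{isotopysect}

\begin{proof}[Proof of Lemma~\ref{keylem}]
Let $\{\phi_t\}_{t\in[0,1]}$ be an isotopy with $\phi_0$ the identity and $\phi_1=\phi$. Let $\Phi_s$ be the gradient flow of $f$. For $s\geq0$ the handlebodies $\Phi_s(H_1)$ are nested, their intersection is $K_1$, and each includes into $H_1$ by a homotopy equivalence. The same is true of $\Phi_s(H_2)$ and $K_2$ for $s\leq0$. Define
$$\eta_{s,t}=\phi_t\circ\Phi_s.$$
For $q=(s,t)$, write $C(q)$ for $C(\eta_q|_\Sigma)$. We say that $q$ has \textit{label} $n$ if $C(q)$ contains a meridian of $H_n$. A point may have both labels or neither.

We first label the boundary of a large rectangle. Let $s\geq0$. A loop in $\eta_{s,t}(\Sigma)$ that is null-homotopic in $\phi_t(H_1)$ is also null-homotopic in $\eta_{s,t}(H_1)$. Recall that every regular level contains an essential loop. Thus $(s,t)$ has label $1$ provided that, for all $z$ in some open interval, each component of $\eta_{s,t}(\Sigma)\cap T_z$ lies in a disk or a ball in $\phi_t(H_1)$.

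If $t$ is $0$ or $1$, then $\phi_t(H_1)=H_1$, and $T_z\cap H_1$ is a disk for $z$ near $\pi$. So $(s,0)$ and $(s,1)$ have label $1$ for all $s\geq0$.

Now fix any $t_0$. By Sard's theorem, some level torus $T_{z_0}$ meets $\phi_{t_0}(K_1)$ in finitely many points. Surround these points by disjoint balls in the interior of $\phi_{t_0}(H_1)$. For all $(t,z)$ near $(t_0,z_0)$ and all large $s$, the balls lie in $\phi_t(H_1)$ and contain $\eta_{s,t}(H_1)\cap T_z$. Such points $(s,t)$ have label $1$. By compactness of $[0,1]$, there is an $s_0>0$ such that $(s_0,t)$ has label $1$ for every $t$.

The same arguments apply to $H_2$ when $s\leq0$, with $z$ near $0$ in place of $z$ near $\pi$. After increasing $s_0$, we obtain a rectangle $\Omega=[-s_0,s_0]\times[0,1]$ with the following properties, where $q_0=(0,0)$ and $q_1=(0,1)$.
\begin{itemize}
\item[(a)] The points $q_0$ and $q_1$ divide $\partial\Omega$ into two closed arcs. Every point of one arc has label $1$, and every point of the other has label $2$.
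\item[(b)] $C(q_0)$ contains $w_3$, and $C(q_1)$ contains $\phi^{-1}(w_3)$.
\end{itemize}

By \eqref{semi} and compactness, (a) and (b) survive a small perturbation of the third coordinate of the family of embeddings $\eta_q|_\Sigma$. In a generic two-parameter family of functions on a surface, every critical point has the local form $\pm x^m\pm y^2$ with $2\leq m\leq4$. Moreover, no function in the family has four critical points on one level, since this has codimension three. (These are standard consequences of multijet transversality; see~\cite{Ce,GG}.) We may therefore assume that every $\eta_q|_\Sigma$ is tame.

Let $U_n\subset\Omega$ be the set of points with label $n$. It is open by \eqref{semi}, so $Z=\Omega\setminus(U_1\cup U_2)$ is compact. Lemma~\ref{levellem} applies at every point of $Z$. Let $Z'$ be the set of $p\in Z$ for which $C(p)$ is disjoint from some standard pair, and let $Z''=Z\setminus Z'$.

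We claim that $Z'$ and $Z''$ are both open in $Z$. Let $p,q\in Z$ with $q$ so close to $p$ that $C(p)\subset C(q)$. If $p\in Z''$, then clearly $q\in Z''$. If $p\in Z'$, then Lemma~\ref{exchangelem} shows that $C(p)$ cuts $\Sigma$ into four punctured spheres. Any additional loop would create a pair of pants, which Lemma~\ref{levellem} forbids at $q$. So $C(q)=C(p)$ and $q\in Z'$, proving the claim.

Thus $Z'$ and $Z''$ are disjoint compact sets. Choose disjoint open neighborhoods $N'\supset Z'$ and $N''\supset Z''$ in $\Omega$. By \eqref{semi}, we can arrange that for each $q\in N'$ the set $C(q)$ contains $C(p)$ for some $p\in Z'$, and likewise for $N''$ and $Z''$. Define
\begin{align*}
O'&=N'\cup\{q \mid C(q)\text{ contains a standard pair}\},\\
O''&=N''\cup\{q \mid C(q)\text{ contains a non-standard defining pair}\}.
\end{align*}
These sets are open. They are also disjoint, for the following reasons. By Lemma~\ref{uniquelem}, if $C(q)$ contains a standard pair, then it contains no other defining pair. By Lemma~\ref{exchangelem}, if $q\in N'$, then every defining pair in $C(q)$ is standard. By the definition of $Z''$, if $q\in N''$, then $C(q)$ contains no standard pair.

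The open sets $U_n^*=U_n\cup N'\cup N''$, for $n=1,2$, cover $\Omega$, and
$$U_1^*\cap U_2^*=O'\cup O''.$$
By (a), the points $q_0$ and $q_1$ are joined by a path in $U_1^*$ and by a path in $U_2^*$. Since $\Omega$ is simply connected, the Mayer--Vietoris sequence shows that they are joined by a path in $U_1^*\cap U_2^*$. By (b), $q_0$ lies in $O'$, so the whole path does. In particular $q_1\notin O''$, and the defining pair $\phi^{-1}(w_3)\subset C(q_1)$ is standard.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}
\label{mainsect}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\phi\in G$ be in the kernel of $\rho$. It acts trivially on $\pi_1(T^3)$, so it is isotopic to the identity in $T^3$ by Waldhausen's theorem~\cite{W}. Lemma~\ref{keylem} gives $\lambda\in L$ such that $\phi\lambda$ preserves $w_3$. By Lemma~\ref{stablem}, $\phi\lambda\in L$, and hence $\phi\in L$. Since $\rho$ is injective on $L$, the element $\phi$ is trivial. Together with Lemma~\ref{sectionlem}, this shows that $G=L$ and that $\rho:G\to\SOut(F_3)$ is an isomorphism.

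Let $\widehat G$ be the group of isotopy classes of all automorphisms of $(T^3,\Sigma)$, including those that reverse orientation. Let $G^\pm\subset\widehat G$ be the subgroup that preserves each handlebody. It contains $G$ with index two, and the map $\nu(x)=-x$ represents the other coset. Since $\rho(\nu)$ has determinant $-1$, the map $\rho:G^\pm\to\Out(F_3)$ is an isomorphism.

The involution $\iota$ swaps the handlebodies and commutes with $\nu$ and with $G=L$. Therefore
$$\widehat G=G^\pm\times\langle\iota\rangle\cong\Out(F_3)\times\Z/2\Z.$$
The subgroup $\Mod(T^3,\Sigma)$ has index two in $\widehat G$ and does not contain $\iota$, so it projects isomorphically onto the first factor. Explicitly, the isomorphism sends $\phi$ to $\rho(\phi)$ if $\phi$ preserves the handlebodies, and to $\rho(\iota\phi)$ if it swaps them.
\end{proof}

Under this isomorphism, the six generators $\alpha_{ij}$ of~\cite{J} become the automorphisms $a_i\mapsto a_ja_i$. The half-diagonal translation $\sigma=\iota\nu$ becomes the automorphism that inverts every $a_i$. Conjugation by the latter exchanges left and right Nielsen automorphisms, so these seven elements generate $\Out(F_3)$. This recovers Johnson's theorem and shows that his eighth generator $\tau$ is redundant.

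\begin{proof}[Proof of Corollary~\ref{kernelcor}]
The involution $\iota$ acts on $\pi_1(T^3)$ by $-I$. The kernel in question therefore corresponds to the preimage of $\{\pm I\}$ under $\Out(F_3)\to GL_3(\Z)$. This preimage contains the kernel $IO_3$ of that map with index two.

Let $IA_3$ be the kernel of $\operatorname{Aut}(F_3)\to GL_3(\Z)$, so that $IO_3=IA_3/F_3$. Magnus~\cite{Ma} proved that $IA_3$ is finitely generated, so $IO_3$ is as well. Krsti\'c and McCool~\cite{KM} proved that $IA_3$ is not finitely presented. An extension of finitely presented groups is finitely presented, so $IO_3$ is not finitely presented either. Both conclusions pass to a finite extension.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{linearcor} and~\ref{splitcor}]
By Lemma~\ref{sectionlem}, $L$ is a subgroup of the handlebody group of $H_1$ that maps isomorphically onto $\SOut(F_3)$. This proves Corollary~\ref{splitcor}.

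The group $L$ lies in the centralizer of $\iota|_\Sigma$ in $\Mod(\Sigma)$. It does not contain $\iota|_\Sigma$, which takes the meridian $d$ to the loop $e$ representing a commutator of $a_1$ and $a_2$. By the theorem of Birman and Hilden~\cite{BH}, the quotient of this centralizer by $\iota|_\Sigma$ is the mapping class group of a sphere with eight marked points. So $L$ embeds in that group.

Bigelow and Budney~\cite{BB}, and independently Korkmaz~\cite{Ko}, proved that the mapping class group of a sphere with marked points has a faithful, finite dimensional complex representation. Restricting it to $L\cong\SOut(F_3)$ and inducing up to $\Out(F_3)$ gives a faithful representation of $\Out(F_3)$.
\end{proof}

\begin{Rem}
The twist $\tau$ of~\cite{J} is isotopy trivial in $T^3$ but acts non-trivially on the first homology of $\Sigma$. Theorem~\ref{mainthm} thus gives a six dimensional representation of $\Out(F_3)$ that does not factor through $GL_3(\Z)$. This conflicts with the statement in~\cite{Ki} that there is no such representation, so we note an example that is independent of our arguments.

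Let $N=\mathbf{Q}^3$, and let $\mathfrak n=N\oplus\Lambda^2N$ be the Mal'cev Lie algebra of the free two-step nilpotent quotient of $F_3$. Then $\operatorname{Aut}(F_3)$ maps to
$$\operatorname{Aut}(\mathfrak n)=\operatorname{Hom}(N,\Lambda^2N)\rtimes GL(N).$$
The inner automorphisms land in the submodule of maps $x\mapsto v\wedge x$. Equivariant projection onto a complementary submodule defines an endomorphism of $\operatorname{Aut}(\mathfrak n)$ that kills them, so $\Out(F_3)$ acts on $\mathfrak n$. The automorphism $a_1\mapsto a_2a_1a_2^{-1}$ gives a non-zero map $N\to\Lambda^2N$ that vanishes on $a_2$ and $a_3$. This map is not of the form $x\mapsto v\wedge x$, so the action does not factor through $GL_3(\Z)$.
\end{Rem}

\end{document}
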